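\documentclass[12pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\sph}{\mathbb{S}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Alg}{\operatorname{Alg}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\title{Extension DGAs and Frobenius congruences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study how commutative a lift of a commutative ring to ring spectra can be, at an odd prime $p$ and after $K(1)$-localization. Our main result is an exact criterion for realizing a ring homomorphism by an $E_{2k}$ map. For flat $E_\infty$ rings, with the source a complete intersection, this is possible if and only if the homomorphism commutes with Frobenius up to an explicit sequence of congruences.

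As an application, we show for every odd $p$ and every $q\geq 2$ that the $K(1)$-local Moore spectrum of $\Z/p^q$ is an $E_{2q-3}$ ring and is not an $E_{2q-1}$ ring. For all odd $n$, this determines when the $E_n$ DGA $\Z/p^q$ is obtained by extension of scalars from the image of $J$ spectrum.
\end{abstract}

\maketitle

\section{Introduction}

Differential graded algebras (DGAs) may be regarded as $H\Z$-algebras \cite{Shipley}, so one can ask which of them come from the sphere spectrum. In \cite{Bay}, Bay{\i}nd{\i}r calls a DGA an extension if it has the form $H\Z\wedge E$ for a ring spectrum $E$. He shows that connective graded monoid algebras are extensions. He also shows that nonzero $\F_p$-algebras are not, at all primes in the $E_\infty$ setting and at $p=2$ in the associative setting. A general obstruction in the $E_\infty$ setting comes from Frobenius lifts: $\pi_0$ of a $K(1)$-local $E_\infty$ ring is a $\delta$-ring \cite{Hopkins}. See \cite{Sz} for a recent obstruction of this kind for schemes.

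Less is known between the associative and the $E_\infty$ case. The basic example is $\Z/p^q$, whose only possible connective lift is the Moore spectrum $\sph/p^q$. For $q=1$, this is not an $E_1$ ring \cite[Example 3.3]{Ang}. Burklund shows that $\sph/p^q$ is an $E_{q-1}$ ring for odd $p$, and he suspects that this is sharp \cite{Bur}. The situation for maps is similar. At height one, $E_\infty$ maps are governed by $\delta$-rings \cite{GH}, whereas $E_2$ maps into even ring spectra are plentiful \cite{CM,HW}.

In this work, we identify the condition that replaces compatibility with Frobenius when $n$ is finite. Throughout, $p$ is an odd prime. Let $J=L_{K(1)}\sph$, let $K$ denote $p$-adic complex $K$-theory and let $K_*X=\pi_*L_{K(1)}(K\wedge X)$. For a $K(1)$-local $E_\infty$ ring $R$, we write $\varphi(a)=a^p+p\theta(a)$ for the Frobenius lift on $\pi_0R$. Smash products, free algebras and monoid algebras over $J$ are formed in $K(1)$-local spectra.

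\begin{definition}\label{def flat}
A $K(1)$-local $E_\infty$ ring $R$ is \emph{flat} if $K_1R=0$ and $K_0R$ is torsion free with trivial Adams operations. In this case $\pi_0R=K_0R$.

A $K(1)$-local $E_\infty$ ring $A$ is a \emph{complete intersection} if it is a pushout $P\wedge_{P'}J$ with $\pi_0P\to\pi_0A$ surjective. Here $P$ and $P'$ are free $E_\infty$ rings on finitely many classes of degree zero, and $P'\to J$ sends the generators to zero.
\end{definition}

Monoid algebras $J[M]$ are flat, and the polynomial algebra $J[x]$ is a complete intersection. More generally, every Frobenius lift on $\Z_p[x_1,\dots,x_d]^\wedge_p$ is realized by a flat complete intersection; see Example \ref{ex polynomial}. Our main result is the following.

\begin{theorem}\label{thm maps}
Let $k\geq1$, let $A$ be a complete intersection and let $R$ be flat. A ring homomorphism $f\colon\pi_0A\to\pi_0R$ is induced by an $E_{2k}$ map $A\to R$ if and only if
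\begin{equation}\label{eq congruence}
f(\varphi^{i}a)\equiv\varphi\big(f(\varphi^{i-1}a)\big)\pmod{p^{(k+1)i}}
\end{equation}
for all $a\in\pi_0A$ and all $i\geq1$.

The congruences are necessary for every $K(1)$-local $E_\infty$ ring $A$. For their sufficiency, flatness of $R$ may be weakened to the condition that $\pi_0R$ is torsion free.
\end{theorem}

\begin{remark}
For $k=0$, the congruences hold for every ring homomorphism by Dwork's lemma. If they hold for all $k$, then $f$ commutes with $\varphi$. The theorem describes the range between these extremes. Flatness is needed for necessity, since every element of $\pi_0K$ is the image of $x$ under an $E_2$ map $J[x]\to K$ \cite{HW}.
\end{remark}

The criterion behaves very differently for units and for multiples of $p$.

\begin{corollary}\label{cor strict}
Let $k\geq1$ and $v\in\Z_p=\pi_0J$. There is an $E_{2k}$ map $J[x]\to J$ carrying $x$ to $v$ if and only if $v^{p-1}=1$ or $p^{k+1}$ divides $v$.
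\end{corollary}

\begin{corollary}\label{cor rigid}
Let $M$ be an abelian group and let $R$ be flat. Every $E_2$ map $J[M]\to R$ commutes with $\varphi$ on $\pi_0$.
\end{corollary}

Localizing, we see that $E_2$ maps between $p$-complete spherical group rings commute with Frobenius on $\pi_0$. The $E_\infty$ maps between such rings are studied in \cite{CNY}.

Our main application of Theorem \ref{thm maps} is to Moore spectra.

\begin{theorem}\label{thm exist}
Let $q\geq2$, let $R$ be a $K(1)$-local $E_\infty$ ring and let $a\in\pi_0R$. Then $R/(p^qa)$ admits the structure of an $E_{2q-3}$ $R$-algebra. In particular, $J/p^q=L_{K(1)}(\sph/p^q)$ is an $E_{2q-3}$ ring.
\end{theorem}

This is within one of the best possible result.

\begin{theorem}\label{thm nonexist}
For $q\geq1$, the spectrum $J/p^q$ does not admit the structure of an $E_{2q-1}$ ring.
\end{theorem}

Thus $K(1)$-locally, Burklund's bound $q-1$ is not sharp for $q\geq3$. The true value is $2q-3$ or $2q-2$, however large $q$ is compared to $p$.

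To state this in terms of DGAs, let $j$ be the connective cover of $J$, i.e.\ the image of $J$ spectrum. By an $E_n$ DGA we mean an $E_n$ $H\Z$-algebra.

\begin{definition}
An $E_n$ DGA is an \emph{extension} if it is equivalent to $H\Z\wedge E$ for an $E_n$ ring spectrum $E$. It is a \emph{$j$-extension} if it is equivalent to $H\Z_p\wedge_jE$ for a connective $E_n$ $j$-algebra $E$.
\end{definition}

\begin{corollary}\label{cor dga}
Let $q\geq1$ and let $n\geq 1$ be odd. The $E_n$ DGA $\Z/p^q$ is a $j$-extension if and only if $n\leq2q-3$. If $n\geq2q-1$, then it is not an extension.
\end{corollary}

\begin{example}
Let $m$ be an element of a cancellative commutative monoid $M$ and let $q\geq2$. Consider the $E_\infty$ map $J[x]\to J[M]$ carrying $x$ to $m$ and an $E_{2q-2}$ map $J[x]\to J$ carrying $x$ to $p^q$. Then $J[M]\wedge_{J[x]}J$ is an $E_{2q-3}$ ring whose $K_0$ is $\Z_p[M]^\wedge_p/(m-p^q)$. This provides lifts of the order $x^e=p^q$ and of the semistable node $xy=p^q$.
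\end{example}

\begin{remark}
Our existence results are $K(1)$-local, or over $j$. We do not prove that $\sph/p^q$ itself is an $E_{2q-3}$ ring. We also do not decide whether $J/p^q$ is an $E_{2q-2}$ ring, and we do not treat $p=2$.
\end{remark}

The proof of Theorem \ref{thm maps} avoids the torsion obstruction groups that come from the $E_n$ cells of $A$. Using Koszul duality, we construct explicit $E_{2k+1}$ maps out of the free $E_\infty$ ring $P$. We then show that their restrictions to $P'$ are trivial, and pass to $P\wedge_{P'}J$ at the cost of one level of commutativity. These maps are analogues of looped James--Hopf invariants. Proposition \ref{prop linear} reflects the known fact that a free commutative algebra is the $E_n$ enveloping algebra of an abelian Lie algebra; compare \cite{Kn}. Graded cell structures and bar-cobar duality are used as in \cite{Bur}.

\medskip
\textbf{Organization} Section \ref{sec free} recalls the $K$-theory of free algebras. In Section \ref{sec maps}, we study $E_n$ maps out of them. Theorems \ref{thm maps} and \ref{thm exist} and the corollaries are proved in Section \ref{sec proofs}. Section \ref{sec nonexist} contains the proof of Theorem \ref{thm nonexist} and does not depend on Section \ref{sec proofs}. Appendix \ref{app} contains a lemma on fibers of unit maps.

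\textbf{Terminology} We use $\infty$-categories as in \cite{HA}. From now on, spectra are $K(1)$-local unless we say otherwise, and $S^d$ denotes $\Sigma^dJ$. Graded spectra have components $X_r$ for $r\geq0$, and we call $r$ the \emph{weight}. We forget gradings by taking the coproduct. A graded spectrum is of \emph{finite type} if each $X_r$ is dualizable, and then $X^\vee$ denotes the weightwise dual. A graded algebra $C$ is \emph{connected} if $C_0=J$, and $\bar C$ denotes its part of positive weight. The free $E_\infty$ ring on $V$ is denoted by $\PP(V)$, and the one on classes $x,y,\dots$ of degree zero by $\PP(x,y,\dots)$. Generators have weight one unless another weight is given.

\section{The $K$-theory of free algebras}\label{sec free}

Fix a topological generator $\gamma$ of $\Z_p^\times$ and let $\psi$ be the corresponding Adams operation. Since $p$ is odd, the map $\pi_0X\to(K_0X)^\psi$ is surjective for every $X$, and it is bijective if $K_1X=0$ \cite{Bous}. We use the Bott class to move classes of even degree to degree zero. Thus $\psi$ acts on $K_0S^{2k}$ by $\gamma^{-k}$.

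For an $E_\infty$ ring $R$, the ring $K_0R$ is a $\delta$-ring and $\psi$ is a $\delta$-ring automorphism. By McClure's theorem \cite[Chapter IX]{BMMS}, \cite{Hopkins}, the free $E_\infty$ $K$-algebra on classes $u_a$ of even degree has even homotopy groups. Its $\pi_0$ is the completed polynomial ring over $\Z_p$ on the classes $\theta^iu_a$ for $i\geq0$. In each weight, this ring agrees rationally with the polynomial ring on the classes $\varphi^iu_a$. These classes are primitive for the coproduct in which the $u_a$ are primitive. We have
\begin{equation}\label{eq theta}
\theta(cu)=c\,\theta u+\theta(c)u^p\quad\text{for } c\in\Z_p,\qquad\text{where }\theta(c)=(c-c^p)/p,
\end{equation}
and $\varphi^iu\equiv p^i\theta^iu$ modulo decomposables. Free $E_\infty$ rings on classes of degree zero are flat.

For an augmented $E_N$ ring $Y$, let $B^NY$ denote the $N$-fold bar construction. If $Y$ is $E_\infty$, this is the $N$-fold suspension of $Y$ in augmented $E_\infty$ rings, with the coalgebra structure given by the pinch maps \cite[5.2.3]{HA}. In particular, $B^N\PP(V)=\PP(\Sigma^NV)$, and the generators are primitive. The unit of the loop-suspension adjunction gives a map of nonunital $E_\infty$ rings
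\[\sigma^N\colon\bar Y\to\Sigma^{-N}\overline{B^NY},\]
where the target is the ring of pointed maps from the $N$-sphere to $\overline{B^NY}$. Therefore $\sigma^N$ kills decomposables. Since $\varphi$ and $\psi$ act on the reduced $K$-cohomology of the $2k$-sphere by $p^k$ and $\gamma^k$, the map $\sigma^{2k}\colon K_0\bar Y\to K_0B^{2k}Y$ satisfies
\begin{equation}\label{eq suspension}
\sigma^{2k}\varphi=p^k\varphi\,\sigma^{2k},\qquad\sigma^{2k}\psi=\gamma^k\psi\,\sigma^{2k}.
\end{equation}

\begin{lemma}\label{lem odd}
Let $N=2k+1$ with $k\geq0$ and let $d=\pm N$.
\begin{enumerate}
\item If $r$ is a sum of distinct powers $p^i$, then multiplication identifies $\PP(S^d)_r$ with the smash product of the corresponding $\PP(S^d)_{p^i}$. Otherwise $\PP(S^d)_r=0$.
\item There is an equivalence $\PP(S^d)_{p^i}\simeq S^d$.
\item The class $\sigma^N\varphi^ix$ is $p^{(k+1)i}$ times a generator of $\pi_N\PP(S^N)_{p^i}$.
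\item There is a generator $\xi_i$ of $\pi_{-N}\PP(S^{-N})_{p^i}$ with $\sigma^N\xi_i=p^{ki}\varphi^ix$.
\end{enumerate}
In (3) and (4), $x$ is the generator of $\PP(S^0)$.
\end{lemma}

\begin{proof}
Let $\iota$ be the generator of $K_0\PP(S^{d-1})$. The bar spectral sequence for $\PP(S^d)=B\PP(S^{d-1})$ starts from the exterior algebra on the classes $\sigma\theta^i\iota$. It collapses because these classes have filtration one. This gives (1). By \eqref{eq theta}, $\psi$ acts on $\sigma\theta^i\iota$ as it does on $\sigma\iota$. The resulting class in $\pi_d\PP(S^d)_{p^i}$ is a $K$-equivalence, which gives (2).

For (3), we have $\sigma^N\varphi^ix=p^{ki}\sigma\varphi^i\iota=p^{(k+1)i}\sigma\theta^i\iota$. For (4), take $d=-N$ and $\xi_i=\sigma\theta^i\iota$. Then $p^i\sigma^N\xi_i=\sigma^{2k+2}\varphi^i\iota=p^{(k+1)i}\varphi^ix$, and $\pi_0\PP(x)$ is torsion free.
\end{proof}

Let $V$ be of finite type and concentrated in positive weights. Then $\PP(V^\vee)$ is of finite type, and its cocommutative coproduct makes $\PP(V^\vee)^\vee$ an $E_\infty$ ring. The inclusion of $V$ extends to an $E_\infty$ map
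\begin{equation}\label{eq norm}
\PP(V)\to\PP(V^\vee)^\vee.
\end{equation}
On the summand of arity $r$, this is the norm map $(V^{\wedge r})_{h\Sigma_r}\to(V^{\wedge r})^{h\Sigma_r}$. It is therefore an equivalence, by $K(1)$-local Tate vanishing \cite{HS}. Taking $V=S^0$, we obtain a pairing between $K_0\PP(x)$ and $K_0\PP(x^*)$.

\begin{lemma}\label{lem pairing}
We have $\langle\varphi^ix,\varphi^ix^*\rangle=p^i$.
\end{lemma}

\begin{proof}
Let $r=p^i$. In weight $r$, the pairing is given by the transfer of $1$ along the diagonal $\Sigma_r\to\Sigma_r\times\Sigma_r$. This is the class of the two-sided regular representation. As a functional on $K^0B\Sigma_r$, the class $\varphi^ix$ evaluates characters at an $r$-cycle $g$, by Atiyah's description of the Adams operations \cite{At}. The character of the two-sided regular representation at $(g,g)$ is the order of the centralizer of $g$, which is $p^i$.
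\end{proof}

\begin{example}\label{ex polynomial}
Let $g_1,\dots,g_d\in\Z_p[x_1,\dots,x_d]^\wedge_p$. Map $P'=\PP(y_1,\dots,y_d)$ to $P=\PP(x_1,\dots,x_d)$ by $y_a\mapsto\theta x_a-g_a$. The image of $\theta^iy_a$ is $\theta^{i+1}x_a$ plus an expression in the $\theta^sx_b$ with $s\leq i$. Hence $K_0P$ is a completed polynomial ring over $K_0P'$ on the $x_a$. It follows that $A=P\wedge_{P'}J$ is a flat complete intersection with $\pi_0A=\Z_p[x_1,\dots,x_d]^\wedge_p$ and $\theta x_a=g_a$. In $\pi_0J[x]$ we have $\theta x=0$. So for $d=1$ and $g_1=0$, there is an $E_\infty$ map $A\to J[x]$ preserving $x$, and it is a $K$-equivalence.
\end{example}

\section{$E_n$ maps out of free algebras}\label{sec maps}

\subsection{Cells and Koszul duality}\label{sec cells}

Fix $N\geq1$. For a connected graded $E_N$ ring $C$, let $Q(C)$ denote its derived indecomposables. We use the following facts; see \cite[Appendix A]{Bur} and \cite[Theorem 13.7]{GKRW}.

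\begin{enumerate}
\item[(a)] There is a natural equivalence $Q(C)\simeq\Sigma^{-N}\overline{B^NC}$, under which the canonical map $\bar C\to Q(C)$ is the suspension map $\sigma^N$. The functor $B^N$ preserves smash products.
\item[(b)] There are functorial skeleta $J=C^{(0)}\to C^{(1)}\to\cdots$ with colimit $C$. The map $C^{(r)}\to C$ is an equivalence in weights at most $r$, and $C^{(r)}$ only depends on these weights of $C$. One obtains $C^{(r)}$ from $C^{(r-1)}$ by attaching $E_N$ cells along a map $\Sigma^{-1}Q(C)_r\to C^{(r-1)}$.
\item[(c)] The functor $B^N$ is an equivalence from connected graded $E_N$ rings to connected graded $E_N$ coalgebras.
\end{enumerate}
Statement (b) also holds for $E_\infty$ rings. It implies that a map of connected graded rings is an equivalence if it is an equivalence on indecomposables. Let $\Ind$ denote the left adjoint of the forgetful functor from $E_\infty$ rings to $E_N$ rings. It preserves cell attachments, skeleta and indecomposables.

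Let $g,g'\colon C\to R$ be $E_N$ maps to an ungraded ring, with a homotopy between their restrictions to $C^{(r-1)}$. By (b), there is a \emph{difference class}
\[d\in[Q(C)_r,R]\]
which vanishes if and only if the homotopy extends over $C^{(r)}$. It is natural for graded maps in $C$, and
\begin{equation}\label{eq difference}
g(c)-g'(c)=d(\sigma^Nc)\qquad\text{for }c\in\pi_0C_r.
\end{equation}

For $C$ of finite type, let $DC=(B^NC)^\vee$. Bar and cobar constructions are finite colimits and limits in each weight, so $DC$ is the $N$-fold cobar construction of $C^\vee$. By (c) and (a), we obtain natural equivalences
\begin{equation}\label{eq bidual}
B^NDC\simeq C^\vee,\qquad Q(DC)\simeq\Sigma^{-N}\bar C^\vee,
\end{equation}
the first of which is an equivalence of coalgebras. By \eqref{eq norm}, there is an equivalence of $E_N$ rings
\begin{equation}\label{eq dual of free}
D\,\PP(\Sigma^{-N}V^\vee)\simeq\PP(V)
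\end{equation}
which is natural in $V$. Hence a graded $E_\infty$ map $\xi\colon\PP(\Sigma^{-N}W^\vee)\to\PP(\Sigma^{-N}V^\vee)$ gives a graded $E_N$ map $D\xi\colon\PP(V)\to\PP(W)$. Naturality for the diagonal and fold maps of $V$ shows that \eqref{eq dual of free} exchanges products and coproducts.

\begin{proposition}\label{prop linear}
Let $P$ be a free $E_\infty$ ring on finitely many classes of degree zero and let $R$ be an $E_\infty$ ring. The tower of spaces $\Map_{E_N}(P^{(r)},R)$ is equivalent to the tower of products $\prod_{1\leq s\leq r}\Map(Q(P)_s,R)$.

In particular, difference classes of $E_N$ maps $P\to R$ do not depend on the chosen homotopy, and two such maps are homotopic if they are homotopic on each skeleton.
\end{proposition}

\begin{proof}
Write $P=\PP(V)=DC$ with $C=\PP(\Sigma^{-N}V^\vee)$. Let $W=\Sigma^{-N}\bar C^\vee$, so that $W\simeq Q(P)$ and $\Sigma^{-N}W^\vee=\bar C$. The identity of $\bar C$ extends to an $E_\infty$ map $\xi\colon\PP(\bar C)\to C$. We claim that the adjoint $\Ind P\to\PP(W)$ of $D\xi$ is an equivalence.

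By \eqref{eq bidual}, the induced map on indecomposables is the composite
\[\Sigma^{-N}\bar C^\vee\xrightarrow{\ \xi^\vee\ }\Sigma^{-N}\overline{\PP(\bar C)}^{\,\vee}\longrightarrow W,\]
where the second map goes from the $E_N$ indecomposables of $\PP(W)$ to its $E_\infty$ indecomposables. This second map preserves the auxiliary grading in which $W$ has degree one. Therefore it vanishes on the summands of arity at least two, and it is an equivalence on the summand of arity one. As $\xi$ is the identity in arity one, the composite is an equivalence. This proves the claim.

Passing to skeleta gives compatible equivalences $\Ind(P^{(r)})\simeq\PP(W_{\leq r})$. Mapping into $R$ identifies the tower. The maps in a tower of products are surjective on all homotopy groups, which gives the last assertions.
\end{proof}

\subsection{Multiplicative maps}

For the rest of this section, $N=2k+1$. Let $\mu$ denote the multiplication of an $E_\infty$ ring, which is an $E_\infty$ map. We say that an $E_N$ map $g$ between $E_\infty$ rings is \emph{multiplicative} if $g\mu$ and $\mu(g\wedge g)$ are homotopic as $E_N$ maps. Every $E_\infty$ map is multiplicative, and so are composites and smash products of multiplicative maps.

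\begin{proposition}\label{prop construction}
Let $z_i$ be classes of degree zero and weight $p^i$. There is a graded multiplicative $E_N$ map $H\colon\PP(x)\to\PP(z_0,z_1,\dots)$ with
\[H(\varphi^ix)=\sum_{s=0}^ip^{(k+1)s}\varphi^{i-s}z_s.\]
\end{proposition}

\begin{proof}
Let $C=\PP(S^{-N})$ and let $C'$ be free on classes $u_i$ of degree $-N$ and weight $p^i$. Define an $E_\infty$ map $\xi\colon C'\to C$ by sending $u_i$ to the class $\xi_i$ of Lemma \ref{lem odd}. Let $H=D\xi$.

First, we show that $H$ is multiplicative. Suppose that $a$ and $b$ are positive and that each is a sum of distinct powers of $p$. Since $p>2$, there are no carries when $a$ and $b$ are added in base $p$. Thus $a+b$ is not a power of $p$. By Lemma \ref{lem odd}, we obtain
\[(C\wedge C)_{p^i}=(C_{p^i}\wedge J)\vee(J\wedge C_{p^i}).\]
So $\xi_i$ is primitive in homotopy. As $C'$ is free, $\xi$ commutes with the coproducts up to a homotopy of graded $E_\infty$ maps. Applying $D$, we find that $H$ is multiplicative.

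Next, $\xi$ commutes with the products, so $H$ commutes with the coproducts. Hence $H(\varphi^ix)$ is primitive of weight $p^i$, and it is a rational linear combination $\sum_sa_s\varphi^{i-s}z_s$. The dual of $H$ is the $E_\infty$ map
\[B^N\xi\colon\PP(z_0^*,z_1^*,\dots)\to\PP(x^*),\]
which carries $z_s^*$ to $p^{ks}\varphi^sx^*$ by Lemma \ref{lem odd}. Pairing with $\varphi^{i-s}z_s^*$ and using Lemma \ref{lem pairing} gives
\[a_sp^{i-s}=\langle\varphi^ix,\,p^{ks}\varphi^ix^*\rangle=p^{ks+i}.\]
Therefore $a_s=p^{(k+1)s}$.
\end{proof}

Given an $E_\infty$ ring $R$ and a sequence $\lambda=(\lambda_0,\lambda_1,\dots)$ in $\pi_0R$, let $h_\lambda\colon\PP(x)\to R$ be the composite of $H$ with the $E_\infty$ map $z_i\mapsto\lambda_i$. This is a multiplicative $E_N$ map, and it satisfies
\begin{equation}\label{eq ghost}
h_\lambda(x)=\lambda_0,\qquad h_\lambda(\varphi^ix)=\varphi\big(h_\lambda(\varphi^{i-1}x)\big)+p^{(k+1)i}\lambda_i\quad(i\geq1).
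\end{equation}

The next proposition shows that triviality of a multiplicative map can be tested on $\pi_0$.

\begin{proposition}\label{prop null}
Let $P'=\PP(y_1,\dots,y_m)$ and let $R$ be an $E_\infty$ ring with $\pi_0R$ torsion free. Let $g\colon P'\to R$ be a multiplicative $E_N$ map with $g(\varphi^iy_a)=0$ for all $i\geq 0$ and all $a$. Then $g$ is homotopic as an $E_N$ map to the trivial map $\epsilon\colon P'\to J\to R$.
\end{proposition}

\begin{proof}
Suppose that $g$ and $\epsilon$ are homotopic on $P'^{(r-1)}$, and let $d\in[Q(P')_r,R]$ be the difference class. By Proposition \ref{prop linear}, it is sufficient to show that $d=0$.

Let $X=B^NP'=\PP(S^N)^{\wedge m}$. We have
\[Q(P'\wedge P')_r=\bigvee_{a+b=r}\Sigma^{-N}X_a\wedge X_b,\]
and $Q(\mu)$ is given by the multiplication of $X$. The difference class of $g\mu$ and the trivial map is $d\circ Q(\mu)$. Since $P'\wedge P'$ is free, Proposition \ref{prop linear} allows us to compute this class from the homotopic map $\mu(g\wedge g)$, using any homotopy on the $(r-1)$-skeleton.

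The map $\mu(g\wedge g)$ is trivial on all of
\[T=P'^{(r-1)}\wedge P'^{(r-1)},\]
and $T$ has the same $(r-1)$-skeleton as $P'\wedge P'$. Using this homotopy, we find that $d\circ Q(\mu)$ vanishes on $Q(T)_r$. The summands $\Sigma^{-N}X_a\wedge X_b$ with $a,b>0$ lift to $Q(T)_r$. Thus $d$ vanishes on all products $\Sigma^{-N}X_a\wedge X_b\to\Sigma^{-N}X_r$ with $a,b>0$.

By Lemma \ref{lem odd}, $X_r$ is a wedge of smash products of the spheres $\PP(S^N)_{p^i}$. A summand with at least two factors is the isomorphic image of a summand of such an $X_a\wedge X_b$. So $d$ vanishes on it. A summand with one factor occurs only if $r=p^i$, and it corresponds to one of the generators $y_a$. On this summand, $d$ is an element $\delta\in\pi_0R$. By \eqref{eq difference} and Lemma \ref{lem odd},
\[p^{(k+1)i}\delta=g(\varphi^iy_a)=0.\]
Hence $\delta=0$, and $d=0$.
\end{proof}

\section{Proof of the results on $E_n$ maps and quotients}\label{sec proofs}

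We use the following consequence of Dunn additivity \cite[5.1.2.2]{HA}. The two-sided bar construction is a symmetric monoidal functor of a span of associative algebras. Therefore, for a span $A_1\leftarrow A_0\to A_2$ of $E_n$ rings, $A_1\wedge_{A_0}A_2$ is functorially an $E_{n-1}$ ring. For a span of $E_\infty$ rings, this is the structure underlying the pushout.

\subsection{Proof of Theorem \ref{thm maps}}

\begin{proof}[Proof of sufficiency]
Assume that $\pi_0R$ is torsion free and that \eqref{eq congruence} holds. Write $A=P\wedge_{P'}J$ with $P=\PP(x_1,\dots,x_d)$ and $P'=\PP(y_1,\dots,y_m)$. Let $\tilde f$ be the composite of $\pi_0P\to\pi_0A$ with $f$.

By \eqref{eq congruence} and \eqref{eq ghost}, there is for each $a$ a multiplicative $E_{2k+1}$ map $\PP(x_a)\to R$ that agrees with $\tilde f$ on all the classes $\varphi^ix_a$. Multiplying these maps in $R$ gives a multiplicative $E_{2k+1}$ map $h\colon P\to R$. The ring $\pi_0R$ is torsion free and $p$-complete, so a ring homomorphism $\pi_0P\to\pi_0R$ is determined by its values on the $\varphi^ix_a$. Hence $h$ induces $\tilde f$.

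The composite $P'\to P\xrightarrow{h}R$ is multiplicative. It carries each $\varphi^iy_a$ to zero, because these classes vanish in $\pi_0A$. By Proposition \ref{prop null}, this composite is trivial as an $E_{2k+1}$ map. We therefore have a map of spans of $E_{2k+1}$ rings
\[(P\leftarrow P'\to J)\longrightarrow(R\leftarrow J\to J).\]
It induces an $E_{2k}$ map $A\to R$ whose restriction to $P$ is $h$. Since $\pi_0P\to\pi_0A$ is surjective, this map induces $f$.
\end{proof}

\begin{proof}[Proof of necessity]
Let $R$ be flat. Precomposing with the $E_\infty$ map that classifies $a\in\pi_0A$, we reduce to the case of an $E_{2k}$ map $g\colon P=\PP(x)\to R$ and $a=x$. In this proof, skeleta and indecomposables are taken in $E_{2k}$ rings. We show by induction on $r$ that $g$ is homotopic on $P^{(r)}$ to some $h_\lambda$. The congruences then follow from \eqref{eq ghost}.

Suppose that $g$ and $h_\lambda$ are homotopic on $P^{(r-1)}$, with difference class $d\colon Q(P)_r\to R$. The spectrum $Q(P)_r=\Sigma^{-2k}\PP(S^{2k})_r$ has finite free $K$-theory concentrated in even degrees. Since $K_1R=0$, the class $d$ is determined by the $\psi$-equivariant homomorphism $K_0Q(P)_r\to K_0R$ that it induces.

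Let $\iota=\sigma^{2k}x$. Rationally, $K_0Q(P)_r$ is spanned by monomials in the classes $\varphi^i\iota$. On a monomial with $\ell$ factors, $\psi$ acts by $\gamma^{k(1-\ell)}$. Since $k\geq1$ and $R$ is flat, $d$ kills decomposables. Thus $d=0$ unless $r=p^i$ for some $i$.

If $r=p^i$, then $d$ is determined by $\delta=d(\theta^i\iota)\in\pi_0R$. By \eqref{eq difference} and \eqref{eq suspension},
\[g(\varphi^ix)-h_\lambda(\varphi^ix)=p^{ki}d(\varphi^i\iota)=p^{(k+1)i}\delta.\]
Replace $\lambda_i$ by $\lambda_i+\delta$. This does not change $h_\lambda$ on $P^{(r-1)}$, because $H$ is graded and $z_i$ has weight $r$. By \eqref{eq ghost}, the left hand side above becomes zero. As $\pi_0R$ is torsion free, the new difference class is zero. This completes the induction.
\end{proof}

\subsection{Proof of Theorem \ref{thm exist} and the corollaries}

By Example \ref{ex polynomial}, Theorem \ref{thm maps} applies to $A=J[x]$. Both sides of \eqref{eq congruence} are ring homomorphisms in $a$. So for the homomorphism carrying $x$ to $v$, the congruences reduce to
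\begin{equation}\label{eq strict}
v^{p^i}\equiv\varphi(v)^{p^{i-1}}\pmod{p^{(k+1)i}}\qquad\text{for all }i\geq1.
\end{equation}
They hold whenever $p^{k+1}$ divides $v$, since $p^{i-1}\geq i$.

\begin{proof}[Proof of Theorem \ref{thm exist}]
Take $k=q-1$. By \eqref{eq strict}, there is an $E_{2q-2}$ map $J[x]\to\PP(y)$ carrying $x$ to $p^qy$. Compose it with the $E_\infty$ map $y\mapsto a$ and extend scalars. We obtain a map $R[x]\to R$ of $E_{2q-2}$ $R$-algebras carrying $x$ to $p^qa$. Together with the augmentation $x\mapsto0$, this makes $R\wedge_{R[x]}R$ an $E_{2q-3}$ $R$-algebra. The augmentation exhibits $R$ as the cofiber of $x$ on the module $R[x]$. Therefore the underlying module of this algebra is $R/(p^qa)$.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor strict} and \ref{cor rigid}]
Let $R$ be flat and let $v\in\pi_0R$ be a unit satisfying \eqref{eq strict} for some $k\geq1$. Write $\varphi(v)=v^p(1+pw)$. Since $p$ is odd, $(1+pw)^{p^{i-1}}-1$ is $p^iw$ times a unit. Hence $w$ is divisible by $p^{ki}$ for all $i$, and $\varphi(v)=v^p$.

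Applying this to the images of the elements of $M$ proves Corollary \ref{cor rigid}. For $R=J$ the map $\varphi$ is the identity, so a unit satisfies \eqref{eq strict} exactly when $v^{p-1}=1$. If $p$ divides $v$, the case $i=1$ of \eqref{eq strict} says that $p^{k+1}$ divides $v$, and this implies the other cases. This proves Corollary \ref{cor strict}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor dga}]
In this proof, spectra are not localized. Since $\pi_{-1}J=\Z_p$ is torsion free, the connective cover of $J/p^q$ is $j/p^q$. If $n\leq2q-3$, this is an $E_n$ $j$-algebra by Theorem \ref{thm exist}. The $E_n$ DGA $H\Z_p\wedge_jj/p^q$ is discrete, so it is equivalent to $\Z/p^q$.

Conversely, a connective $j$-module $E$ with $H\Z_p\wedge_jE\simeq H\Z/p^q$ is equivalent to $j/p^q$ by the Hurewicz theorem. If $E$ is an $E_n$ ring, then so is $L_{K(1)}E\simeq J/p^q$. Theorem \ref{thm nonexist}, which is proved below, gives $n<2q-1$.

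Finally, let $E$ be an $E_n$ ring spectrum with $H\Z\wedge E\simeq H\Z/p^q$. Its $H\Z$-nilpotent completion \cite{Bous} is again an $E_n$ ring. The $s$-th layer of the defining tower is $H\Z\wedge E\wedge(\tau_{\geq1}\sph)^{\wedge s}$, which is $s$-connective. So the completion is connective and has the same homology as $E$. It is therefore $\sph/p^q$, and again $n<2q-1$.
\end{proof}

\section{Moore spectra are not $E_{2q-1}$}\label{sec nonexist}

We restate the result to be proved in this section.

\begin{theorem}[Theorem \ref{thm nonexist}]
For $q\geq1$, the spectrum $J/p^q$ does not admit the structure of an $E_{2q-1}$ ring.
\end{theorem}

\begin{proof}
Let $N=2q$ and $v=p^q$, and suppose that $J/v$ is an $E_{N-1}$ ring. The group $\pi_0(J/v)$ is cyclic of order $v$, so the unit generates it. Thus the fiber of the unit map is $v\colon J\to J$. By Lemma \ref{lem fiber}, there is a nonunital $E_N$ ring $I$ with underlying spectrum $J$, and a map of nonunital $E_N$ rings $I\to J$ of degree $v$.

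Give $t$ weight one, and let $C$ be the connected graded $E_N$ ring with $\bar C=I\wedge\overline{J[t]}$. The induced map $C\to J[t]$ is multiplication by $v$ in each positive weight. It gives a map of graded $E_\infty$ rings
\[F\colon Y=\Ind D(J[t])\longrightarrow Y'=\Ind DC.\]
By \eqref{eq bidual}, the indecomposables of $Y$ and $Y'$ are $S^{-N}$ in each positive weight, and $F$ acts on them by $v$.

Free $K$-algebras on even classes have even homotopy. By induction on skeleta, all attaching maps of $K\wedge Y$ and $K\wedge Y'$ are therefore null. Hence $K_0Y$ and $K_0Y'$ are free $\delta$-rings on classes $w_r$ and $u_r$ of weight $r\geq1$. In weights at most $p$, a basis of $K_0Y$ consists of $\theta w_1$ and the monomials in the $w_r$. Define the \emph{length} of a monomial to be its number of factors, and give $\theta w_1$ length $p$. We do the same for $Y'$. For $r\leq p$, we have
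\[F(w_r)\equiv vu_r,\qquad\psi w_r\equiv\gamma^qw_r,\qquad\psi u_r\equiv\gamma^qu_r\]
modulo terms of length at least two.

Let $b$ be the coefficient of $\theta u_1$ in $F(w_p)$, and let $c$ be the coefficient of $\theta w_1$ in $\psi w_p$. The following two claims contradict each other.

\medskip
\underline{Claim 1:} The coefficient $b$ is a unit. Moreover, $c=0$.

The rings $K_0B^NY$ and $K_0B^NY'$ are free $\delta$-rings on the primitive classes $z_r=\sigma^Nw_r$ and $z_r'=\sigma^Nu_r$. By \eqref{eq suspension}, we have $\sigma^N\theta w_1=p^{q-1}\varphi z_1$. It follows that $F(z_r)=vz_r'$ and $\psi z_r=z_r$ for $r<p$, and that
\[F(z_p)=vz_p'+bp^{q-1}\varphi z_1',\qquad\psi z_p=z_p+c\gamma^{-q}p^{q-1}\varphi z_1.\]

By \eqref{eq bidual}, the unit map $D(J[t])\to Y$ induces a map of coalgebras $J[t]^\vee\to B^NY$. It is an equivalence in weight one. Let $e_r\in K_0B^NY$ be the image of the class dual to $t^r$. Then $e_r$ is fixed by $\psi$. By naturality for $C\to J[t]$, the class $F(e_r)$ is divisible by $v$. Write
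\[e_p=c_0z_p+\alpha z_1^p+\beta\,\theta z_1+(\text{terms of length between $2$ and $p-1$}).\]

Consider the component of the $p$-fold coproduct in which every factor has weight one. It carries $e_p$ to $e_1^{\otimes p}$, which is a unit multiple of $z_1^{\otimes p}$. It carries $z_1^p$ to $p!\,z_1^{\otimes p}$ and $\theta z_1$ to $-(p-1)!\,z_1^{\otimes p}$, and it kills the other basis elements. Therefore $\beta$ is a unit.

By \eqref{eq theta}, the coefficient of $(z_1')^p$ in $F(e_p)$ is
\[c_0bp^{q-1}+\alpha v^p+\beta\,\theta(v)\equiv p^{q-1}(c_0b+\beta)\pmod{p^q}.\]
This is divisible by $v$, so $c_0$ and $b$ are units. Finally,
\[0=\psi e_p-e_p=c_0c\gamma^{-q}p^{q-1}\varphi z_1,\]
and so $c=0$.

\medskip
\underline{Claim 2:} The coefficient $b$ is divisible by $p$.

Let $m_r=F(w_r)$, and let $m_r^{(\ell)}$ be its part of length $\ell$. As $c=0$, we have $\psi w_r=\gamma^qw_r+G_r(w_1,\dots,w_{r-1})$ for $r\leq p$, where $G_r$ is a polynomial with no constant or linear terms. Since $F$ commutes with $\psi$,
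\begin{equation}\label{eq invariance}
\psi m_r-\gamma^qm_r=G_r(m_1,\dots,m_{r-1}).
\end{equation}
Let $\nu$ denote the $p$-adic valuation and put $n_\ell=\sum_{i=1}^{\ell-1}\nu(\gamma^{qi}-1)$. Let $e=1+\nu(q)$ and $g=\gcd(q,p-1)$. For $1\leq i\leq p-1$, the number $\nu(\gamma^{qi}-1)$ equals $e$ if $p-1$ divides $qi$, and it is zero otherwise. Hence
\[n_{p-1}+e=n_p=ge\leq gp^{\nu(q)}\leq q.\]

We show by induction on $\ell\leq p-1$ that $m_r^{(\ell)}$ is divisible by $p^{q-n_\ell}$ for all $r\leq p$. For $\ell=1$, we have $m_r^{(1)}=vu_r$. The operation $\psi$ multiplies a monomial of length $\ell$ by $\gamma^{q\ell}$ and adds longer terms. So the part of length $\ell$ of \eqref{eq invariance} expresses $(\gamma^{q\ell}-\gamma^q)m_r^{(\ell)}$ as a linear combination of coefficients of shorter parts and of products of such coefficients. This gives the inductive step. In particular, all parts of length less than $p$ are divisible by $p^e$.

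Now write $m_p^{(p)}=b\,\theta u_1+b'u_1^p$. We have $\psi u_1=\gamma^qu_1$. Taking the coefficient of $u_1^p$ in \eqref{eq invariance} for $r=p$ and using \eqref{eq theta}, we obtain
\[b\,\theta(\gamma^q)+b'(\gamma^{qp}-\gamma^q)\equiv0\pmod{p^e}.\]
Here $\gamma^{qp}-\gamma^q$ has valuation $e$, and $\theta(\gamma^q)$ has valuation $e-1$. Therefore $p$ divides $b$.
\end{proof}

\appendix
\section{}\label{app}

Here we prove the lemma on fibers of unit maps that is used in Section \ref{sec nonexist}.

\begin{lemma}\label{lem fiber}
Let $R$ be an $E_n$ algebra in a stable presentably symmetric monoidal $\infty$-category $\mathcal C$ with unit $\mathbf 1$. The fiber $I\to\mathbf 1$ of the unit map of $R$ underlies a map of nonunital $E_{n+1}$ algebras.
\end{lemma}

\begin{proof}
An object of $\Alg(\mathcal C)_{/\mathbf 1\times\mathbf 1}$ is an associative algebra $A$ with two augmentations $\epsilon_0$ and $\epsilon_1$. This slice category is symmetric monoidal because $\mathbf 1\times\mathbf 1$ is commutative \cite[2.2.2.4]{HA}. The two-sided bar construction
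\[L\colon\Alg(\mathcal C)_{/\mathbf 1\times\mathbf 1}\to\mathcal C_{\mathbf 1/},\qquad L(A)=\mathbf 1\otimes_A\mathbf 1,\]
is symmetric monoidal and preserves sifted colimits.

For a tensor algebra $T=T(V)$, there is a natural cofiber sequence of bimodules $T\otimes V\otimes T\to T\otimes T\to T$. It identifies $L(T(V))$ with the cofiber of $\epsilon_0-\epsilon_1\colon V\to\mathbf 1$. This is a colimit preserving functor $\mathcal C_{/\mathbf 1\times\mathbf 1}\to\mathcal C_{\mathbf 1/}$. Every algebra is a geometric realization of tensor algebras, so $L$ preserves all colimits.

Hence $L$ has a lax symmetric monoidal right adjoint $G$. Mapping out of tensor algebras shows that the underlying object of $G(R)$ is $\mathbf 1\times_R\mathbf 1$. By Dunn additivity, $G(R)$ is an $E_{n+1}$ algebra and both projections to $\mathbf 1$ are $E_{n+1}$ maps. The fiber of the second projection is $I$, and the first projection restricts to the map $I\to\mathbf 1$.
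\end{proof}

\end{document}
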